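\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\al}{\alpha}
\newcommand{\si}{\sigma}
\newcommand{\Good}{\mathcal{G}}
\newcommand{\Cr}{\mathcal{C}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\begin{center}
{\bf\Large Logarithmic delocalization of two-dimensional\\[1mm]
integer-valued Lipschitz functions}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A basic question about a random surface is whether its fluctuations stay
bounded or grow with the distance. We answer it for uniformly distributed
integer-valued functions on $\Z^2$ whose values at neighbouring sites differ
by at most $M$. For every $M\ge 2$ we show that, in the gradient Gibbs measure
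of slope zero, the height difference of two sites $x,y$ has variance of order
$M^2\log(1+|x-y|)$, with absolute constants in both bounds. In particular the
model has no translation-invariant Gibbs measure. The main tool is a
configuration-dependent translation of heights that respects the hard core.
\end{abstract}

\section{Introduction}

Random height functions on a lattice describe interfaces between coexisting
phases. Their interaction depends only on height differences, so the vertical
translations are symmetries. A surface that nevertheless stays near a fixed
level is called localized. In two dimensions one expects a sufficiently
flexible surface to be delocalized, with a variance that grows like the
logarithm of the distance. Two features of a model make this hard to prove. A
hard core forbids the slowly varying deformations on which the arguments of
Mermin--Wagner type are based, and integer heights admit no small deformations
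at all. The uniform measure on integer-valued $M$-Lipschitz functions has both
features.\\

The two difficulties have been studied as follows. For real heights and smooth
potentials, delocalization is due to H.~J.~Brascamp, E.~H.~Lieb and
J.~L.~Lebowitz \cite{BLL}. T.~Richthammer \cite{Ri1,Ri2} showed, in the setting
of particle systems, how to get past a hard core by letting the deformation
depend on the configuration. P.~Mi{\l}o\'s and R.~Peled \cite{MP} used this to
prove that real-valued Lipschitz functions delocalize, and they list the
integer-valued $M$-Lipschitz model as an open case. For integer heights,
J.~Fr\"ohlich and T.~Spencer \cite{FS} treated the Gaussian and the
solid-on-solid potential at high temperature. New proofs and extensions are
given in \cite{AHPS,LO,EL}; on the square lattice they use special properties
of the potential and do not cover the present model. Among models with a hard
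core, delocalization is known for graph homomorphisms from $\Z^2$ to $\Z$
\cite{CPST,DHLRR} and, by A.~Glazman and I.~Manolescu \cite{GM}, for
$1$-Lipschitz functions on the triangular lattice. Closest to our result is the
theorem of P.~Lammers \cite{La}, which gives qualitative delocalization of
$M$-Lipschitz functions on periodic planar graphs of degree three. A.~Karrila
\cite{Ka} obtained the logarithmic rate for $M=1$ on the honeycomb lattice. In
high dimensions, by contrast, $1$-Lipschitz functions are localized \cite{Pe}.
To our knowledge, delocalization on $\Z^2$ has not been proved for any value of
$M$. Here we prove it for all $M\ge2$, and we determine the order of the
variance in both the distance and $M$. The case $M=1$ remains open.\\

Our transformation resembles that of \cite{Ri2} in its design. Sites that cannot be
moved separately without violating the hard core are joined by bonds, and
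clusters of bonds are moved as a whole. The clusters can be recovered from the
image, so the map is injective with a computable density. It has to work only
on good configurations, in which clusters have short range. The gradual slowing
down of the translation in \cite{Ri2} is not available for integers. We
therefore translate one site and carry its cluster along by a reflection, as in
the cluster algorithms of \cite{EHMPS,CP}.

As in \cite{Sh,La}, the task is then to show that the bonds above a level and
the bonds below it cannot both percolate. At degree three, paths of the two
kinds cannot cross. On $\Z^2$ they can, at a site of height $0$ whose
neighbours have heights $M,-M,M,-M$ in cyclic order. The new step
(Lemma~\ref{lecoin}) is that each such crossing may be decided by a fair coin.
To see this we translate the site just behind the crossing downwards, and show
that the resulting damage is enclosed by a circuit along which a path can be
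rerouted. A crossing theorem of L.~K\"ohler-Schindler and V.~Tassion \cite{KT}
then gives fluctuations on one large scale. Reflection positivity, used as by
M.~Aizenman and H.~Duminil-Copin \cite{AD}, carries them to all smaller
scales.\\

Section~\ref{secres} contains the variance bounds (Theorem~\ref{thvar}) and
their consequences for Gibbs measures and finite volumes
(Theorem~\ref{thgibbs}). Section~\ref{secset} fixes the setting and states the
results that we quote. Its lemmas are proved in Section~\ref{secleset}. The
main steps of the proofs of both theorems are in Section~\ref{secmain}, and the
lemmas stated there are proved in Section~\ref{seclemain}.

\section{Results}\label{secres}

\subsection{Logarithmic variance}

For an integer $M\ge1$ let
\[
\Om:=\{h:\Z^2\to\Z \;:\; |h_u-h_v|\le M\text{ for all nearest neighbours }u,v\}.
\]
A probability measure on $\Om$ is a \emph{Gibbs measure} if, given the heights
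outside any finite box, the heights inside are uniformly distributed among
those that give an element of $\Om$. A \emph{gradient Gibbs measure} is defined
in the same way for functions modulo an additive constant. By a theorem of
S.~Sheffield, there is exactly one ergodic gradient Gibbs measure of slope zero
(see Section~\ref{secgibbs}). We denote it by $\nu_M$. It is the
infinite-volume version of the uniform distribution on $M$-Lipschitz functions.
We write $|\cdot|$ for the maximum norm.

\begin{thm}\label{thvar}
There are absolute constants $0<c<C<\infty$ such that for every $M\ge2$ and all
$x,y\in\Z^2$
\[
cM^2\log(1+|x-y|)\;\le\;\Var_{\nu_M}(h_x-h_y)\;\le\;CM^2\log(1+|x-y|).
\]
\end{thm}

The main assertion is the lower bound. The upper bound is a by-product of the
reflection positivity argument.

\subsection{Absence of translation-invariant Gibbs measures}

\begin{thm}\label{thgibbs}
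Let $M\ge2$.
\begin{enumerate}
\item[(a)] No Gibbs measure on $\Om$ is invariant under the translations of
$\Z^2$.
\item[(b)] Let $\lambda_N$ be the uniform distribution on the integer-valued
$M$-Lipschitz functions on $D_N$. Here $D_N$ is either the box
$\{-N,\dots,N\}^2$ with an arbitrary boundary condition from $\Om$, or the
torus $(\Z/N\Z)^2$ with $h_0=0$. Then for every $L$
\[
\frac1{\#D_N}\sum_{v\in D_N}\lambda_N(|h_v|\le L)\to0\qquad(N\to\infty).
\]
\end{enumerate}
\end{thm}

\section{Setting}\label{secset}

\subsection{Gibbs measures}\label{secgibbs}

Rectangles are understood as subsets of $\Z^2$, and $\La_n:=[-n,n]^2$. A
\emph{face} is a unit square of the lattice. Connectedness refers to nearest
neighbours, and $*$-connectedness also allows the diagonals of faces. Diameters
are measured in the maximum norm. We write $\mu(f)$ for an expectation. The
letters $c,C$ denote positive absolute constants that may change from line to
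line.

Ergodicity refers to the translations of $\Z^2$. The ergodic components of a
translation-invariant (gradient) Gibbs measure are again (gradient) Gibbs
measures, see \cite[Chapter~3]{Sh}. The \emph{slope} of a translation-invariant
measure is the expectation of $(h_{e_1}-h_0,h_{e_2}-h_0)$. The Lipschitz
constraint is a convex nearest-neighbour potential, and slope zero lies in the
interior of the set of allowed slopes. The results of
\cite[Chapters~6, 8 and~9]{Sh} therefore give the following.
\begin{enumerate}
\item[(S1)] There is exactly one ergodic gradient Gibbs measure of slope zero.
\item[(S2)] Every ergodic Gibbs measure on $\Om$ is extremal, and under it
$h_0$ has a log-concave distribution. In particular $h_0$ has finite variance.
\end{enumerate}
We use (S1) only to identify a limit, and (S2) only for Theorem~\ref{thgibbs}.

\subsection{Monotonicity and crossings}

Fix an integer $H\ge1$. Let $D\subset\Z^2$ be finite, let $I=(I_v)_{v\in D}$ be
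intervals, and let $s=(s_v)_{v\in D}$ be real numbers, which we call centres.
Let $\pi^{I,s}$ be the probability measure on $\Z^D$ with weights
\begin{equation}\label{pi}
\prod_{v\in D}1_{\{g_v\in I_v\}}\,e^{-(g_v-s_v)^2/H}
\prod_{\text{edges }uv\subset D}1_{\{|g_u-g_v|\le M\}}.
\end{equation}
We use this only when the set of $g$ with positive weight is finite and
nonempty. A boundary condition outside $D$ can be absorbed into the intervals.

\begin{lem}\label{lemono}
The measure $\pi^{I,s}$ is positively associated. It increases stochastically
when centres or endpoints of the intervals are increased.
\end{lem}

For a random set of edges of $\Z^2$ let $\Cr(a,b)$ be the event that it
contains a left-right crossing of $[-a,a]\times[-b,b]$. We quote Theorem~1 of
\cite{KT} for the aspect ratio $24$.
\begin{enumerate}
\item[(KT)] There is an increasing homeomorphism $\psi$ of $[0,1]$ with the
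following property. If the law $\Pb$ of a random set of edges is positively
associated and invariant under all automorphisms of $\Z^2$, then
$\Pb(\Cr(24n,n))\ge\psi\big(\Pb(\Cr(n,24n))\big)$ for all $n\ge1$.
\end{enumerate}

\subsection{Confined surfaces}

We approximate $\nu_M$ by surfaces in a weak confining potential. The
\emph{confined model} with centre $s$ has the conditional distributions
\eqref{pi}, with all centres equal to $s$ and all heights restricted to
$[1-H,H]$. A measure $\mu$ is \emph{reflection positive} in a line, with
corresponding reflection $\theta$, if $\mu(F\cdot\overline{F\circ\theta})\ge0$
for every local function $F$ of the heights in one of the two closed
half-planes.

\begin{lem}\label{leconf}
For every $H$ there are $s\in(0,\frac12)$ and a Gibbs measure $\mu$ of the
confined model with centre $s$ such that the following holds.
\begin{enumerate}
\item[(a)] $\mu$ is invariant under all automorphisms of $\Z^2$, positively
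associated, and reflection positive in the lines $\{x_1=0\}$ and
$\{x_1+x_2=0\}$.
\item[(b)] $m:=\mu(h_0)\in[0,\frac12]$, and
$\mu((h_0-s)^2)\le H(1+\log(2M+1))$.
\item[(c)] The covariance $G(x):=\mu(h_0h_x)-m^2$ satisfies $G\ge0$ and
$\sum_xG(x)\le H$.
\end{enumerate}
\end{lem}

For such a measure the function $S(p):=\sum_xG(x)e^{ip\cdot x}$ is continuous,
has the symmetries of the square, and satisfies $0\le S\le H$. For every finite
linear combination we have
\begin{equation}\label{fourier}
\Var_\mu\Big(\sum_xf_xh_x\Big)
=\frac1{4\pi^2}\int_{[-\pi,\pi]^2}\Big|\sum_xf_xe^{ip\cdot x}\Big|^2S(p)\,dp.
\end{equation}
Applied to $h_{e_1}-h_0$ and $h_{e_2}-h_0$, this gives
\begin{equation}\label{grad}
\int_{[-\pi,\pi]^2}|p|^2S(p)\,dp\le CM^2.
\end{equation}
The next lemma is a variant of the monotonicity that underlies the
sliding-scale infrared bound of \cite{AD}.

\begin{lem}\label{lespec}
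If $p,q\in[-\pi,\pi]^2$ and $8|p|\le|q|$, then $|p|^2S(p)\le C|q|^2S(q)$.
\end{lem}

\section{Proof of the lemmas from Section~\ref{secset}}\label{secleset}

\subsection{Monotonicity: Lemma~\ref{lemono}}

Let $w$ and $w'$ be the weights \eqref{pi} for the smaller and the larger
parameters. Then $w(g)w'(g')\le w(g\wedge g')w'(g\vee g')$, since this holds
for each factor. For the Gaussian factor it amounts to
$(g_v-g_v')(s_v'-s_v)\ge0$ when $g_v\ge g_v'$. Both assertions follow from the
four functions theorem \cite{AhD}, that is, from the inequalities of
Fortuin--Kasteleyn--Ginibre and Holley for nonnegative weights.

\subsection{Confined surfaces: Lemma~\ref{leconf}}

For $s\in(0,1)$ let $\mu_s^+$ and $\mu_s^-$ be the limits, as $N\to\infty$, of
the confined model in $\La_N$ with the constant boundary conditions $H$ and
$1-H$. By Lemma~\ref{lemono} these are monotone limits, and they are the
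largest and the smallest Gibbs measure. They are thus invariant under
automorphisms and positively associated. No edge joins the two open sides of a
line from (a). In $\La_N$ the two halves of the configuration are therefore
independent given the heights on the line, and their conditional laws are
mirror images. This proves reflection positivity. Let
$m^\pm(s):=\mu_s^\pm(h_0)$.

Let $Z_N(s|h)$ be the partition function in $\La_N$ with boundary condition $h$
and site weights $\exp((2sg_v-g_v^2)/H)$. For fixed $M$ and $H$, its logarithm
depends on $h$ only up to $O(N)$. Indeed, let $g^-$ and $g^+$ be the smallest
and largest extension of another boundary condition. Then
$g\mapsto(g\vee g^-)\wedge g^+$ produces an extension of that boundary
condition, and it changes $g$ only within distance $2H$ of the boundary. For
$s<s'$, convexity shows that $\log Z_N(s'|h)-\log Z_N(s|h)$ is at least the
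conditional expectation of $2(s'-s)H^{-1}\sum_{v\in\La_N}g_v$ at centre $s$,
and at most that at centre $s'$. Integrating the first bound with respect to
$\mu_s^+$ and the second with respect to $\mu_{s'}^-$, we get
$m^+(s)\le m^-(s')$. Hence $\mu_s^+=\mu_s^-$ for all but countably many $s$.

Consider such an $s<\frac12$. Under $\mu_s^-$ the law of $1-h$ is
$\mu_{1-s}^+$, which dominates $\mu_s^+$. The law of $-h$ belongs to the centre
$-s$ and the interval $[-H,H-1]$, so it is dominated by $\mu_s^+$. Thus
$0\le m^+(s)\le\frac12$. As $m^+$ is nondecreasing, its derivative exists
almost everywhere and has integral at most $\frac12$ over $(0,\frac12)$. We can
therefore choose $s$ as above with $(m^+)'(s)\le2$, and we set $\mu:=\mu_s^+$.

Positive association gives $G\ge0$. For a finite set $B$ and small $t>0$,
reweighting $\mu$ by $\exp(2tH^{-1}\sum_{x\in B}h_x)$ raises the centres in $B$
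to $s+t$. The resulting measure is dominated by $\mu_{s+t}^+$. Comparing the
expectations of $h_0$ as $t\downarrow0$ gives $2H^{-1}\sum_{x\in B}G(x)\le2$,
which proves (c).

It remains to bound the second moment. A boundary condition $h$ has at most
$(2M+1)^{\#\La_N}$ extensions to $\La_N$. One of them is obtained by truncating
$h_v$ at $\pm(H-\operatorname{dist}(v,\La_N^c))_+$. It vanishes outside a
boundary layer, so its weight \eqref{pi} is at least $\exp(-\#\La_N-O(N))$. The
conditional expectation of $H^{-1}\sum_{v\in\La_N}(g_v-s)^2$ equals the entropy
minus the logarithm of the total weight. It is thus at most
$\#\La_N\,(1+\log(2M+1))+O(N)$. Integrating with respect to $\mu$ and letting
$N\to\infty$ completes (b).

\subsection{Comparison of Fourier modes: Lemma~\ref{lespec}}

We use one of the two systems of coordinates
\[
(a,b;u,v)=(x_1,x_2;p_1,p_2)\quad\text{or}\quad
(a,b;u,v)=\Big(x_1+x_2,\,x_1-x_2;\,\frac{p_1+p_2}2,\,\frac{p_1-p_2}2\Big).
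\]
In both of them $p\cdot x=ua+vb$, and $\mu$ is reflection positive for
$a\mapsto-a$. Fix $v$ and let $\gamma(a):=\sum_bG(a,b)e^{ivb}$, where sums
over $b$ extend over lattice sites. The function $\gamma$ is real, even and
summable. For finitely many real numbers $f_0,f_1,\dots$, apply reflection
positivity to
\[
F=\sum_{a\ge0}f_a\sum_{|b|\le N}e^{ivb}(h_{(a,b)}-m).
\]
Dividing by $N$ and letting $N\to\infty$ gives
$\sum_{a,a'}f_af_{a'}\gamma(a+a')\ge0$. By Hamburger's theorem there is a
positive measure $\kappa$ with $\gamma(a)=\int\lambda^a\kappa(d\lambda)$ for
$a\ge0$. Since $\sum_{a\ge0}\gamma(2a)<\infty$, it is concentrated on $(-1,1)$
and integrates $(1-\lambda^2)^{-1}$. Summing over $a$ we obtain
\[
(1-\cos u)\,S=\int
\frac{(1-\lambda^2)(1-\cos u)}{(1-\lambda)^2+2\lambda(1-\cos u)}\,\kappa(d\lambda).
\]
For each $\lambda\in(-1,1)$ the integrand is nondecreasing in $u\in(0,\pi]$,
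and so is $u^2/(1-\cos u)$. Hence $u^2S$ is nondecreasing in $u\in[0,\pi]$ for
fixed $v$. By symmetry the same holds with $u$ and $v$ exchanged.

We may assume $0\le p_2\le p_1$, $0\le q_2\le q_1$ and $p\ne0$. Put
$t:=q_1/4\ge2p_1$, $p':=(t,p_2)$ and $q':=(q_1,q_2\wedge\frac{q_1}2)$. The
first system of coordinates gives $p_1^2S(p)\le t^2S(p')$ and
$S(q')\le4S(q)$. In the second system both coordinates of $p'$ lie in
$[\frac t4,\frac{3t}4]$, and both coordinates of $q'$ lie in
$[t,3t]\subset[0,\pi]$. So $S(p')\le12^4S(q')$, and the lemma follows.

\section{Proof of Theorems~\ref{thvar} and \ref{thgibbs}: Main steps}
\label{secmain}

\subsection{Basic constants}

We fix $M\ge2$ and set
\[
k:=\Big\lfloor\frac{M-2}{22}\Big\rfloor,\qquad
\tau:=4k+1,\qquad \si:=M-14k-1.
\]
Then
\begin{equation}\label{const}
M\ge22k+2,\qquad \si>2k,\qquad 3\si>M+2k,\qquad k+1\ge M/44.
\end{equation}
The parameter $k$ serves only to produce the factor $M^2$. On a first reading
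one may take $k=0$, $\tau=1$ and $\si=M-1$. The requirement $\si>0$ is what
excludes $M=1$.

Let $n$ be a large integer, and let
\[
r:=4n,\qquad H:=(28Mn)^2.
\]
We take $\mu$, $s$, $m$ and $S$ from Lemma~\ref{leconf} for this $H$, and we
suppress their dependence on $n$. The law of $-h$ under $\mu$ is denoted by
$\mu^*$.

\subsection{The bond process and the generalized translation}

Let $h\in\Om$ and $\al\in\frac12\Z$. An edge $uv$ is called
\[
\text{an \emph{upper $\al$-bond} if }h_u+h_v>2\al+M,\qquad
\text{a \emph{lower $\al$-bond} if }h_u+h_v<2\al-M.
\]
These are exactly the edges on which the hard core is violated when one
endpoint is reflected at the level $\al$ and the other is not. Both endpoints
of an upper $\al$-bond lie strictly above $\al$, and both endpoints of a lower
$\al$-bond lie strictly below $\al$.

We now translate a given site $y$ downwards by $\tau$. Let $\al:=h_y-\tau/2$,
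and let $A$ be the set of sites joined to $y$ by upper $\al$-bonds, including
$y$ itself. If $A$ is finite, we define the \emph{generalized translation}
\[
(T_yh)_v:=\begin{cases}2\al-h_v&\text{for }v\in A,\\
h_v&\text{for }v\notin A.\end{cases}
\]

\begin{lem}\label{letrans}
\begin{enumerate}
\item[(a)] The function $h':=T_yh$ lies in $\Om$ and satisfies $h'\le h$ and
$h'_y=h_y-\tau$. For every edge $vw$ with $v\in A$ and $w\notin A$ we have
$h'_v+h'_w\ge2\al-M$.
\item[(b)] $T_y$ is injective. If $F$ is an event on which $A$ is finite and
$\al\ge\frac12$, then $\mu(T_yF)\ge\mu(F)$ and $\mu^*(T_yF)\ge\mu^*(F)$.
\end{enumerate}
\end{lem}

Consider the $24$ strips $[-24n,24n]\times[2in,2(i+1)n]$ with $-12\le i\le11$,
together with their images under the exchange of coordinates. Let $X$ be the
event that each of these $48$ strips is crossed lengthwise both by upper
$(-k-\frac12)$-bonds and by lower $(k+\frac12)$-bonds. Our first aim is
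\begin{equation}\label{half}
\mu(X)\le\tfrac12.
\end{equation}

\subsection{Routes and good configurations}

Let $P=P(h):=\{v:h_v>k\}$. The set of \emph{good configurations} is
\[
\Good:=\{h\in\Om:\text{ every $*$-component of $P(h)$ that meets $\La_{5r}$
has diameter less than }r\}.
\]
We also fix a strip, a starting set and a target,
\[
Q:=[-4r,4r]\times[-r,r],\qquad Q_0:=[-4r-1,-4r]\times[-r,r],\qquad
J:=\{v:v_1\ge4r\}.
\]
An ordered pair $(x,y)$ of neighbours is \emph{tight} if $h_y-h_x>M-\tau$. Let
$\xi=(\xi_x)_{x\in\Z^2}$ be fair signs, independent of each other and of $h$.
For $W\subset Q$, a \emph{$W$-step} from $u\in P$ to $y\in P$ is one of the
following.
\begin{enumerate}
\item[(1)] An \emph{edge step}: $u$ and $y$ are neighbours.
\item[(2)] A \emph{diagonal step}: $u$ and $y$ are opposite corners of a face
whose four heights have a positive sum.
\item[(3)] A \emph{jump over $x$}: $u$ and $y$ are opposite neighbours of a
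site $x\in Q$ with $|h_x|\le k$. If $x\in W$ we require $\xi_x=+$, and if
$x\notin W$ we require that $(x,y)$ is tight.
\end{enumerate}
A step \emph{uses} its two endpoints, and in addition the other two corners in
case (2) and the site $x$ in case (3). A \emph{$W$-route} is a finite sequence
of sites of $P$ in which each site leads to the next by a $W$-step. Let $E_W$
be the event that there is a $W$-route from $Q_0$ to $J$.

As $W$ grows from $\emptyset$ to $Q$, these events interpolate between the bond
process and a rule that is symmetric in the two signs.

\begin{lem}\label{legood}
$X\subset\Good\cap E_\emptyset$.
\end{lem}

\begin{lem}\label{lecoin}
Let $\Pb$ be the joint law of $(h,\xi)$, where $h$ has law $\mu$ or $\mu^*$.
For all $W\subset Q$ and $x\in Q\setminus W$,
\[
\Pb(\Good\cap E_W)\le\Pb(\Good\cap E_{W\cup\{x\}}).
\]
\end{lem}

Comparing two percolation rules through a modification at one pivotal site is a
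standard scheme, see \cite{AG}. Here the modification is $T_y$, which is not
local. Define the mirrored configuration by
$h^*_{(v_1,v_2)}:=-h_{(v_2,v_1)}$ and $\xi^*_{(v_1,v_2)}:=-\xi_{(v_2,v_1)}$.

\begin{lem}\label{leexcl}
The pairs $(h,\xi)$ and $(h^*,\xi^*)$ cannot both belong to $\Good\cap E_Q$.
\end{lem}

Let $h$ have law $\mu$. Then $h^*$ has law $\mu^*$, and $h\in X$ if and only if
$h^*\in X$. By Lemmas~\ref{legood} and \ref{lecoin}, each of the two events in
Lemma~\ref{leexcl} has probability at least $\mu(X)$. As they are disjoint,
\eqref{half} follows.

\subsection{Fluctuations on one scale}

Let $\bar h$ be the average of $h$ over $\La_n$. We say that a family of bonds
is \emph{sparse} if its crossing event $\Cr(24n,n)$ has $\mu$-probability at
most $191/192$.

\begin{lem}\label{lelevel}
There is an absolute constant $c>0$ such that the following holds for all
$n\ge n_0(M)$ and all $\al\in\frac12\Z$ with $|\al-s|\le M$. If the lower
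$\al$-bonds are sparse, then $\mu(\bar h\ge\al)\ge c$. If the upper $\al$-bonds
are sparse, then $\mu(\bar h\le\al)\ge c$.
\end{lem}

The event $X$ is an intersection of $96$ crossing events. By \eqref{half} and
the invariance of $\mu$, the lower $(k+\frac12)$-bonds or the upper
$(-k-\frac12)$-bonds are sparse. Recall that $\mu(\bar h)=m\in[0,\frac12]$. If
$k\ge1$ or $m\le\frac14$, then both levels have distance at least $(k+1)/4$
from $m$, and Lemma~\ref{lelevel} gives
\begin{equation}\label{dev}
\mu\big(|\bar h-m|\ge(k+1)/4\big)\ge c.
\end{equation}
If $k=0$ and $m>\frac14$, we use the levels $0$ and $1$ instead. Endpoints of
upper $0$-bonds have height at least $1$, and endpoints of lower $1$-bonds have
height at most $0$. A lengthwise crossing of $[-24n,24n]\times[-n,n]$ by the
former thus excludes a lengthwise crossing of $[-n,n]\times[-24n,24n]$ by the
latter. So one of the two families is sparse, and \eqref{dev} holds again. By
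\eqref{const} we conclude that, for $n\ge n_0(M)$ and an absolute constant
$c_1>0$,
\begin{equation}\label{onescale}
\Var_\mu(\bar h)\ge c_1M^2.
\end{equation}

\subsection{Final steps of the proof}

\paragraph{Theorem~\ref{thvar}.}
We use the elementary fact that $\int_{[-\pi,\pi]^2}(1-\cos p\cdot x)|p|^{-2}dp$
lies between two positive multiples of $\log(1+|x|)$.

Average Lemma~\ref{lespec} over $|q|\ge\pi/2$ and apply \eqref{grad}. This
gives $S(p)\le CM^2|p|^{-2}$ for $|p|\le\pi/16$. By \eqref{grad} the integral
of $S$ over the remaining $p$ is at most $CM^2$. Thus \eqref{fourier} yields
\begin{equation}\label{upper}
\mu\big((h_x-h_0)^2\big)\le CM^2\log(1+|x|).
\end{equation}

For the lower bound we apply \eqref{fourier} to $\bar h$. The squared Fourier
transform of the averaging kernel is at most $1\wedge C(n|p|)^{-2}$. Let
$\eta\in(0,1)$, and let $q\in[-\pi,\pi]^2$ with $|q|\ge n^{-1/4}$. We use
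$S\le H$ for $|p|\le\eta/n$, Lemma~\ref{lespec} for $\eta/n<|p|\le|q|/8$, and
\eqref{grad} for $|p|>|q|/8$. Together with \eqref{onescale} this gives
\[
c_1M^2\le C\eta^2M^2+C\log(2/\eta)\,|q|^2S(q)+\frac{CM^2}{n^2|q|^4}.
\]
The last term is at most $CM^2/n$. Choosing $\eta$ to be a small absolute
constant, we get $S(q)\ge cM^2|q|^{-2}$ for all large $n$ and all
$|q|\ge n^{-1/4}$. Hence for every fixed $x$
\begin{equation}\label{lower}
\liminf_{n\to\infty}\mu\big((h_x-h_0)^2\big)\ge cM^2\log(1+|x|).
\end{equation}

Gradients take finitely many values, so along a subsequence their laws under
$\mu$ converge to a translation-invariant measure $\nu$. By
Lemma~\ref{leconf}(b) we have $h_0/H\to0$ in probability. So with probability
tending to one, the restriction to $[1-H,H]$ has no effect on the conditional
distribution in a fixed box. For the same reason the ratios of the weights
\eqref{pi} of the extensions to that box tend to $1$ in probability. Thus $\nu$
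is a gradient Gibbs measure. Since $h_x-h_0$ is bounded, $\nu$ inherits
\eqref{upper} and \eqref{lower}. The first of these gives
$(h_{Ne_i}-h_0)/N\to0$ in $L^2(\nu)$, so almost every ergodic component of
$\nu$ has slope zero. By (S1) we have $\nu=\nu_M$, and Theorem~\ref{thvar} is
proved.

\paragraph{Theorem~\ref{thgibbs}.}
If there were a translation-invariant Gibbs measure, there would be an ergodic
one. By (S2) its height differences would have mean zero and uniformly bounded
variance. By (S1) its gradients would have law $\nu_M$. This contradicts
Theorem~\ref{thvar}, so (a) holds.

For (b), regard a sample of $\lambda_N$ as an element of $\Om$, using the
boundary condition or periodic extension. Shift it so that a uniformly chosen
site of $D_N$ becomes the origin. The space $\Om$ is the union of the compact
open sets $\{h_0=j\}$, so every subsequence of the resulting laws has a vaguely
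convergent subsequence. Shifts, and uniform resampling in a fixed box, preserve
the class of local functions with compact support. The fraction of sites near
the boundary, or near the pinned site of the torus, tends to zero. Every vague
limit is therefore invariant under both operations. If it were nonzero, its
normalization would contradict (a). So all limits vanish, which is (b).

\section{Proof of the lemmas from Section~\ref{secmain}}\label{seclemain}

\subsection{Properties of the generalized translation: Lemma~\ref{letrans}}

We have $2\al\in\Z$ and $h>\al$ on $A$, so $h'$ is integer-valued and
$h'\le h$. Also $h'_y=2\al-h_y=h_y-\tau$. Absolute height differences are
unchanged inside $A$ and outside $A$. Let $vw$ be an edge with $v\in A$ and
$w\notin A$. It is not an upper $\al$-bond of $h$ by the definition of $A$, and
it is not a lower one because $h_v>\al$. Hence
$|h'_v-h'_w|=|2\al-h_v-h_w|\le M$. Moreover
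$h'_v+h'_w=2\al-(h_v-h_w)\ge2\al-M$. This proves (a).

The last inequality says that no edge leaving $A$ is a lower $\al$-bond of
$h'$. The upper $\al$-bonds of $h$ inside $A$ become lower $\al$-bonds of $h'$.
So from $h'$ we recover first $\al=h'_y+\tau/2$, then $A$ as the cluster of $y$
formed by lower $\al$-bonds, and then $h$. Thus $T_y$ is injective.

Split $F$ according to the countably many values of $(\al,A)$. On each part,
$T_y$ is a fixed involution acting on finitely many heights. Under $\mu$ and
$\mu^*$, the centre $\pm s$ and the midpoint $\pm\frac12$ of the allowed
interval are at most $\al$. Replacing an allowed height $t>\al$ by $2\al-t$
therefore gives an allowed height and does not decrease the site weight in
\eqref{pi}. By the Gibbs property the measure of each part does not decrease
under $T_y$. The images are disjoint, and (b) follows.

\subsection{Good configurations: Lemma~\ref{legood}}

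We first record the following fact.
\begin{equation}\label{turn}
\parbox{0.85\textwidth}{Let $|h_x|\le k$ and let $(x,y)$ be tight. If $u\in P$
is a neighbour of $x$ and $u-x$ is perpendicular to $y-x$, then there is a
diagonal step from $u$ to $y$.}
\end{equation}
Indeed, $h_y\ge M-5k>k$. The fourth corner $z$ of the face is a neighbour of
$y$, so $h_y+h_z\ge2h_y-M\ge M-10k>0$. Also $h_x+h_u>0$.

Let $h\in X$ and suppose that $h\notin\Good$. Then $P$ has a $*$-connected
subset of diameter exactly $r$ that meets $\La_{5r}$, and thus lies in
$\La_{6r}=\La_{24n}$. Since $r=4n$, this set contains a $*$-path across one of
the $48$ strips in the short direction. Such a path shares a site with every
lengthwise nearest-neighbour crossing of the strip. But endpoints of lower
$(k+\frac12)$-bonds are not in $P$, a contradiction.

Next, the strip $[-24n,24n]\times[0,2n]$ contains a self-avoiding path of upper
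$(-k-\frac12)$-bonds from the column $\{v_1=-4r-1\}$ to the column
$\{v_1=4r+1\}$ with all inner sites in $Q$. On each of its edges the two
heights have sum at least $M-2k>2k$. So every edge has an endpoint in $P$, and
all heights on the path are at least $-k$. Let $u,x,y$ be consecutive sites
with $x\notin P$. Then $u,y\in P$, $|h_x|\le k$, and
$h_y-h_x\ge M-2k-2h_x\ge M-4k$, so $(x,y)$ is tight. If the path is straight at
$x$, we have a jump from $u$ to $y$. Otherwise we have a diagonal step by
\eqref{turn}. Deleting the sites outside $P$ thus leaves a $\emptyset$-route
from $Q_0$ to $J$.

\subsection{Key estimate: Lemma~\ref{lecoin}}

We condition on all signs other than $\xi_x$. In this proof, steps and routes
are $W$-steps and $W$-routes with jumps over $x$ excluded, unless we say
otherwise. Let $R=R(h)$ be the set of sites that can be reached from $Q_0$ by a
route. In particular $Q_0\cap P\subset R$. Let
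$E^0:=\{R\cap J\ne\emptyset\}$.

For a neighbour $y$ of $x$ let $F_y$ be the set of all $h\in\Good\setminus E^0$
such that
\begin{enumerate}
\item[(i)] $|h_x|\le k$, and $2x-y$ is the only neighbour of $x$ in $R$;
\item[(ii)] $y\in P$, and there is a route from $y$ to $J$.
\end{enumerate}
The four sets $F_y$ are disjoint. Let $F_y^t$ be the part of $F_y$ on which
$(x,y)$ is tight.

\paragraph{Reduction.}
We claim that
\begin{equation}\label{piv}
(\Good\cap E_W)\setminus E^0\subset\bigcup_yF_y^t,\qquad
\bigcup_yF_y\cap\{\xi_x=+\}\subset(\Good\cap E_{W\cup\{x\}})\setminus E^0.
\end{equation}
The second inclusion is immediate. For the first, take a $W$-route from $Q_0$
to $J$ in the original sense. It must jump over $x$. Let $y$ be the end of its
last such jump. Then $(x,y)$ is tight and (ii) holds, so $y\notin R$. By
\eqref{turn}, neither of the two neighbours of $x$ in the perpendicular
direction is in $R$. The first jump over $x$ starts in $R$, and so it starts at
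$2x-y$. This gives (i).

It now suffices to show that $T_y$ is defined on $F_y^t$, with
$\al\ge\frac12$, and that
\begin{equation}\label{image}
T_yF_y^t\subset F_y\setminus F_y^t.
\end{equation}
For then Lemma~\ref{letrans}(b) gives $\Pb(F_y^t)\le\frac12\Pb(F_y)$, and the
lemma follows from \eqref{piv}.

Fix $h\in F_y^t$, and let $\al$ and $A$ be as in the definition of $T_y$. Since
$h_y\ge M-5k$, we have $\al\ge M-7k-\frac12>k+\frac12$ and $2\al-M\ge\si$. So
$A$ is a connected subset of $P(h)$, and $x\notin A$. As $h$ is good, $A$ has
diameter less than $r$. Let $h':=T_yh$. Then $h'$ is good because $h'\le h$.
Moreover $h'_x=h_x$ and $h'_y\ge M-9k-1>k$. Since $h'_y-h'_x\le M-\tau$, the
pair $(x,y)$ is not tight for $h'$. To prove \eqref{image} it remains to show
that $R(h')=R(h)$ and that $h'$ has a route from $y$ to $J$.

\paragraph{The set $R$ does not change.}
Every site of $A$ is joined to $y\notin R(h)$ by edge steps, so $R(h)$ contains
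neither a site of $A$ nor a neighbour of one. Every site used by a step is an
endpoint or a neighbour of an endpoint. Steps between sites of $R(h)$ therefore
use no site of $A$, and they remain steps for $h'$. Thus $R(h)\subset R(h')$.

Conversely, since $h\ge h'$, edge steps and diagonal steps for $h'$ are steps
for $h$. A jump for $h'$ over a site outside $A$ is a jump for $h$, because the
height of that site is the same and the height of the endpoint is not smaller.
A jump for $h'$ over a site of $A\subset P(h)$ can be replaced by two edge
steps for $h$. Thus $R(h')\subset R(h)$.

\paragraph{The outer boundary of $A$ remains connected.}
Let $O$ be the infinite component of $\Z^2\setminus A$. Its complement lies in
the smallest rectangle containing $A$. The set $Q_0$ is connected, has diameter
$2r$, and avoids $A$ because $Q_0\cap P(h)\subset R(h)$. Hence $Q_0\subset O$.
Steps within $R(h)$ use no site of $A$, so $R(h)\subset O$, and then $x\in O$
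by (i).

Let $\partial$ be the set of edges between $O$ and its complement. Each of them
has an endpoint in $A$, and $xy\in\partial$. Both $O$ and its complement are
connected, so the duals of these edges form a simple cycle. This orders
$\partial$ cyclically in such a way that consecutive edges lie on a common
face. By Lemma~\ref{letrans}(a),
\begin{equation}\label{shield}
h'_v+h'_w\ge\si>2k\qquad\text{for all }vw\in\partial.
\end{equation}
Let $B$ be the set of endpoints of edges of $\partial$ that lie in $P(h')$. By
\eqref{shield} every edge of $\partial$ has an endpoint in $B$. If it has two,
they are joined by an edge step. We show that consecutive edges have endpoints
in $B$ that coincide or are joined by an edge step or a diagonal step for $h'$.

If the two edges are opposite sides of a face, then the heights $h'$ on this
face have sum at least $2\si>0$. Any two of its corners in $P(h')$ are then
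joined by a step. Otherwise the edges are $vw$ and $vw'$ for some corner $v$.
If $v\in B$ there is nothing to show. If not, then $h'_v\le k$, and $w,w'\in B$
have heights at least $\si-h'_v$. The fourth corner has height at least
$\si-h'_v-M$. By \eqref{const} the sum over the face is at least
\[
3\si-2h'_v-M\ge3\si-2k-M>0,
\]
so $w$ and $w'$ are joined by a diagonal step. Since $y\in B$, we conclude that
$h'$ has a route from $y$ to every site of $B$.

\paragraph{Rerouting.}
Take a route for $h$ from $y$ to $J$. If one of its diagonal steps uses a third
site of $P(h)$, replace this step by two edge steps. After this, no step uses a
site of $P(h)$ other than its endpoints.

Suppose that the route ends outside $O$. Then a site $v\in A$ with largest
first coordinate lies in $J$. The edge from $v$ to $v+e_1$ belongs to
$\partial$ and has both endpoints in $J$. So $B$ meets $J$, and we are done.

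Otherwise let $v$ be the last site of the route outside $O$, and let $v'\in O$
be its successor. The steps from $v'$ onwards use no site of $A$, so they are
steps for $h'$. It remains to reach $v'$ from $B$. If the step from $v$ to $v'$
is an edge step, then $vv'\in\partial$ and $v'\in B$. In the other two cases
let $w$ be any further site used by the step. Then $w\notin P(h)$, so
$w\notin A$, and $w$ is a neighbour of $v'$, so $w\in O$. Thus $vw\in\partial$.
Since $h'_w=h_w\le k$, we get $v\in B$.

If the step is a jump, it remains one for $h'$, because $v\in P(h')$ and the
heights of $w$ and $v'$ are unchanged. If it is diagonal, the argument just
given applies to both of the other corners $w,w'$. By \eqref{shield} and the
Lipschitz condition, $h'_{w'}\ge(\si-M)/2$. The sum over the face is therefore
\[
(h'_v+h'_w)+h'_{w'}+h'_{v'}>\si+\frac{\si-M}2+k>0,
\]
and the step remains a diagonal step for $h'$. This proves \eqref{image}.

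\subsection{Planarity: Lemma~\ref{leexcl}}

Let $(h,\xi)\in\Good\cap E_Q$, and draw a $Q$-route from $Q_0$ to $J$ as a
polygonal line. Each site of the route lies in a $*$-component of $P$ that
contains a site of $Q_0$ or the end of a jump. Such a component meets
$[-4r-1,4r+1]\times[-r-1,r+1]$ and has diameter less than $r$. So the line runs
from $\{v_1\le-4r\}$ to $\{v_1\ge4r\}$ inside $\{|v_2|\le2r\}$.

Suppose that also $(h^*,\xi^*)\in\Good\cap E_Q$. Exchanging coordinates gives a
second line, from $\{v_2\le-4r\}$ to $\{v_2\ge4r\}$ inside $\{|v_1|\le2r\}$.
Its steps have endpoints with $h<-k$, its diagonals lie in faces with negative
sum, and its jumps pass over sites with $|h|\le k$ and $\xi=-$.

The two lines must intersect. They cannot meet in the interior of a face, since
the sum over that face would have both signs. If they meet on an edge, they
share a lattice site. In view of the heights, this must be a site $x$ over
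which both lines jump. Then $\xi_x$ equals both $+$ and $-$, a contradiction.

\subsection{From sparse bonds to heights: Lemma~\ref{lelevel}}

We treat lower bonds. The proof for upper bonds is the same with all
inequalities between heights reversed.

The set of lower $\al$-bonds is a decreasing function of $h$, so it is
positively associated, and its law is invariant under automorphisms. By (KT),
its crossing event $\Cr(n,24n)$ fails with probability at least
$c_0:=1-\psi^{-1}(191/192)>0$. A path from $\La_n$ to the complement of
$\La_{3n}$ crosses $[n,3n]\times[-3n,3n]$, or one of its three rotations about
the origin, in the short direction. Let $K$ consist of the sites outside
$\La_{3n}$ and all sites joined to them by lower $\al$-bonds, and let
$D:=\Z^2\setminus K$. By positive association, $\mu(\La_n\subset D)\ge c_0^4$.
Let $w_0:=(3n+1,0)$. By Lemma~\ref{leconf}(b), for $n\ge n_0(M)$ the event
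\[
\{\La_n\subset D\}\cap\{|h_{w_0}|\le H/2\}
\]
has probability at least $c_0^4/2$. On this event we condition on $K$ and on
the heights in $K$. It suffices to show that the conditional probability of
$\{\bar h\ge\al\}$ is at least $\frac14$.

Apart from the boundary condition, the conditioning imposes only that no edge
between $D$ and $K$ is a lower $\al$-bond. The restriction to $[1-H,H]$ is
automatic in $D$, because $H/2+10Mn\le H-1$. So the conditional law in $D$ is
$\pi^{I,s}$. Here $I_v=\Z$ if $v$ has no neighbour in $K$. Otherwise
$I_v=[a_v,b_v]$, where
\[
b_v=M+\min_wh_w,\qquad
a_v=\max_w\big((h_w-M)\vee(2\al-M-h_w)\big)\ge2\al-b_v,
\]
and $w$ runs over the neighbours of $v$ in $K$. Let $I'$ be obtained by
enlarging each $[a_v,b_v]$ to $[2\al-b_v,b_v]$, and write $\pi_t$ for the
measure with intervals $I'$ and constant centre $t$. By Lemma~\ref{lemono} the
conditional law dominates $\pi_s$. The measure $\pi_\al$ is invariant under
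$h\mapsto2\al-h$, so $\pi_\al(\bar h\ge\al)\ge\frac12$ and $\pi_\al(h_v)=\al$.

It remains to compare $\pi_s$ with $\pi_\al$. Since $|\al-s|\le M$,
Lemma~\ref{lemono} places $\pi_s$ between the laws of $h-M$ and $h+M$ under
$\pi_\al$. Hence $|\pi_s(h_v)-\al|\le M$. The sum of the two relative entropies
of $\pi_s$ and $\pi_\al$ with respect to each other is
\[
\frac{2(\al-s)}H\sum_{v\in D}\big(\pi_\al(h_v)-\pi_s(h_v)\big)
\le\frac{2M^2(7n)^2}{(28Mn)^2}=\frac18.
\]
By Pinsker's inequality the two measures differ by at most $\frac14$ on every
event. So $\pi_s(\bar h\ge\al)\ge\frac14$, and the lemma holds with
$c=c_0^4/8$.

\end{document}
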